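\documentclass[10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsubsection}
\newtheorem{introthm}{Theorem}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prp}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qp}{\overline{\mathbb{Q}}_p}
\newcommand{\Zp}{\overline{\mathbb{Z}}_p}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\ch}{ch}
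\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\spe}{sp}

\begin{document}
\title[Hodge classes and bad reduction]{Specialization of Hodge Classes on Abelian Varieties with Bad Reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hodge classes; abelian varieties; bad reduction; algebraic cycles; Shimura varieties}
\subjclass{14C25, 14K15, 11G18}

\begin{abstract}
We show that every Hodge class on an abelian variety over a $p$-adic field comes from the Chern character of a rational combination of vector bundles on the special fiber of a projective model. The reduction is arbitrary, and one combination works in all $\ell$-adic realizations and in rigid cohomology. Consequently, Hodge classes on abelian varieties and on products of curves specialize to algebraic cycles on every projective model. This extends Milne's rationality conjecture, recently proved at places of good reduction, to all finite places.
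\end{abstract}

\maketitle

\section*{Introduction}

\subsubsection*{Milne's rationality conjecture}
An algebraic cycle on a variety over $\Qp$ can be reduced modulo $p$: one takes its closure in an integral model and intersects with the special fiber. No such operation is available for a Hodge class. Our purpose is to show that, on an abelian variety, the cycle modulo $p$ predicted by the Hodge conjecture nevertheless exists.

Suppose first that $A$ is an abelian variety over $\Qb$ with good reduction $A_0$. A Hodge class $\gamma$ on $A$ gives a class in each cohomology theory of $A_0$. Milne conjectured that its pairing with a complementary product of divisors on $A_0$ is a rational number, the same in every theory; cf.~\cite[4.1]{milne:rational}. The point is that the divisors need not lift to $A$. The conjecture was proved in the 2026 preprint~\cite{openai:rationality}. Using the Hodge conjecture for CM abelian varieties~\cite{openai:cm}, it is also shown there that $\gamma$ specializes to an algebraic class on $A_0$.

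Both results assume good reduction. In a footnote to Conjecture~A of~\cite{milne:abelian}, Milne calls for a version with bad reduction, without fixing a formulation. We will prove one for the special fibers of integral models, and another for the graded pieces of the weight filtration.

\subsubsection*{Bad reduction}
Let $X$ be a smooth projective variety over $\Qp$. A \textbf{model} of $X$ is a flat projective $\Zp$-scheme $\cX$ with generic fiber $X$. Its special fiber $\cX_0$ may be reducible and non-reduced. For every prime $\ell$ there is a specialization map
\[
 \spe_\ell:H^*_\ell(\cX_0)\to H^*_\ell(X).
\]
For $\ell\neq p$, both sides are $\ell$-adic cohomology. For $\ell=p$, the source is rigid cohomology and the target is de Rham cohomology. A Hodge class $\gamma$ on $X$ has a component $\gamma_\ell$ in each target. Our main result is:

\begin{introthm}\label{main}
Let $A$ be an abelian variety over $\Qp$, and let $\gamma$ be a Hodge class on $A$. There exist a model $\cA$ of $A$ and an element $\xi\in K_0(\cA_0)\otimes\Q$ such that
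\[
 \spe_\ell(\ch(\xi))=\gamma_\ell
\]
for every prime $\ell$, including $\ell=p$.
\end{introthm}

There is no condition on $p$ or on the reduction of $A$. We do not claim that $\xi$ lifts to $\cA$; that would be the Hodge conjecture for $\gamma$.

\subsubsection*{Arbitrary models}
If we ask for a cycle in place of a combination of vector bundles, then any model will do, and the variety can be more general.

\begin{introthm}\label{cycles}
Let $X$ be a smooth projective variety of dimension $d$ over $\Qp$ that is the image of a product of smooth projective curves; for instance, an abelian variety. Let $\cX$ be any model of $X$, and let $\gamma$ be a Hodge class of codimension $d-k$. There is a $k$-dimensional cycle $z$ on $\cX_0$, with rational coefficients, such that
\[
 \int_X\gamma_\ell\cup\spe_\ell(b)=\int_z b
\]
for every prime $\ell$ and every $b\in H^{2k}_\ell(\cX_0)(k)$.
\end{introthm}

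Taking $b$ to be a product of Chern classes, we obtain:

\begin{introthm}\label{rationality}
In the situation of Theorem~\ref{cycles}, let $\mathcal{L}_1,\ldots,\mathcal{L}_k$ be line bundles on $\cX_0$. Then
\[
 \int_X\gamma_\ell\cup\spe_\ell\bigl(c_1(\mathcal{L}_1)\cdots c_1(\mathcal{L}_k)\bigr)
\]
is a rational number independent of $\ell$. The same holds for any monomial of degree $k$ in the Chern classes of vector bundles on $\cX_0$.
\end{introthm}

When $\cX$ is an abelian scheme, the first assertion is Milne's conjecture.

\subsubsection*{The weight filtration}
There is also a formulation that mentions no model. The semi-abelian reduction of $A$ is an extension of an abelian variety $B_0$ by a torus. Let $\Lambda$ be the character group of this torus, tensored with $\Q$, and let $\Lambda'$ be the corresponding space for $A^\vee$. For $\ell\neq p$, the graded space of the weight filtration on $V_\ell(A)$ is the $\ell$-adic realization of the motive
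\[
 M=\Lambda^\vee(1)\oplus h_1(B_0)\oplus\Lambda'
\]
over $\overline{\F}_p$; cf.~\cite[Exp.~IX]{sga7}.

\begin{introthm}\label{graded}
Let $\gamma$ be a Hodge class of codimension $r$ on $A$. For $\ell\neq p$, the class $\gamma_\ell$ lies in $W_0\bigl(H^{2r}_\ell(A)(r)\bigr)$. Its images in $\gr^W_0$, for all $\ell\neq p$, are the realizations of one algebraic class, with rational coefficients, in $(\bigwedge^{2r}M^\vee)(r)$.
\end{introthm}

\subsubsection*{Earlier work}
Besides the results on good reduction recalled above, the closest work is the following. Andr\'e~\cite{andre} raised the question of the rationality of Hodge classes with respect to the uniformization of an abelian variety with multiplicative reduction. Madapusi Pera~\cite[Theorem~4]{mp} proved a rationality theorem of this kind for a unipotent subalgebra of the Mumford--Tate Lie algebra. Kisin and Zhou~\cite{kisin_zhou} proved independence of $\ell$ for Weil--Deligne representations, with values in the Mumford--Tate group, at semi-stable places. Of our results, Theorem~\ref{graded} is the nearest to these, and the simplest to prove. Theorems~\ref{main}--\ref{rationality} also require us to control the cohomology and the $K$-theory of the degenerate fiber.

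\subsubsection*{The method}
The proof in~\cite{openai:rationality} lifts the reduction of $A$, up to isogeny, to a CM abelian variety. In our case the reduction $Y$ is singular, and it is not the reduction of any CM member of the family. We lift it instead to a \emph{singular} variety $Z$ over $\Qb$, with the same configuration of components.

To carry the class $\gamma$ along, we need $Z$ to lie over the boundary of the Shimura variety attached to the Mumford--Tate group of $A$. Such a lift exists because this boundary has no vertical components, by a theorem of Madapusi Pera~\cite{mp}. Hodge theory produces a cohomology class on $Z$ that agrees with the continuation of $\gamma$ on a small \emph{complex} neighborhood. The point defined by $A$ need not lie in that neighborhood. We reach it using the connectedness of the \emph{$p$-adic} residue disc containing both points.

The components of $Z$ are toric bundles over abelian varieties with good reduction. So~\cite{openai:rationality} supplies a cycle on each component of $Y$. Finally, we glue these cycles to a class in $K_0(Y)\otimes\Q$. The obstructions vanish by the Tate conjecture for abelian varieties over finite fields, together with a theorem of Kahn~\cite{kahn}.

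Our theorems depend on the preprints~\cite{openai:rationality,openai:cm}, which are surveyed in~\cite{milne:report}. What we use from them is stated in~\eqref{thm:good} and~\eqref{thm:kahn}.

In \S\ref{sec:special}, we collect facts about the cohomology of special fibers. The degenerating family is described in \S\ref{sec:family}. The central step is Theorem~\ref{thm:transport}, which occupies \S\ref{sec:transport}. We deduce the results above in \S\ref{sec:proofs}.

\section*{Conventions}

\begin{enumerate}
\item We fix a prime $p$ and a field isomorphism $\Qp\simeq\C$, which we treat as an identification. We write $\Zp$ for the valuation ring, $\F$ for its residue field, and $\Qb\subset\Qp$ for the algebraic numbers.
\item $L$ denotes a finite extension of $\Q_p$ within $\Qp$. Every object of finite presentation over $\Zp$ descends to some $\OO_L$.
\item For a projective $\F$-scheme $Y$, we write $H^i_\ell(Y)$ for $H^i_{\text{\'et}}(Y,\Q_\ell)$ if $\ell\neq p$, and for rigid cohomology with coefficients in $\Qp$ if $\ell=p$. For $X$ smooth and projective over $\Qp$, we write $H^i_\ell(X)$ for $H^i_{\text{\'et}}(X,\Q_\ell)$ if $\ell\neq p$, and for $H^i_{\dR}(X/\Qp)$ if $\ell=p$.
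\item A \textbf{Hodge class} of codimension $r$ on $X$ is an element $\gamma\in H^{2r}(X(\C),\Q(r))$ of type $(0,0)$. Its components $\gamma_\ell\in H^{2r}_\ell(X)(r)$ are given by the comparison isomorphisms. For abelian varieties, the families $(\gamma_\ell)_\ell$ so obtained do not depend on the choice in (1), by~\cite[2.11]{deligne}.
\item Chow groups, motives and $K$-groups have rational coefficients from now on.
\end{enumerate}

\section{Cohomology of special fibers}\label{sec:special}

\subsection{Specialization maps}

\subsubsection{}\label{sss:sp}
Let $\cX$ be a model of $X$. For $\ell\neq p$, proper base change identifies $H^i_\ell(\cX_0)$ with the cohomology of $\cX$, and $\spe_\ell$ is restriction to $X$.

For $\ell=p$, recall that if $Y$ is closed in the special fiber of a smooth projective $\OO_L$-scheme $P$, then its rigid cohomology is the de Rham cohomology of its tube $]Y[_P$; cf.~\cite[\S 1]{berthelot}. If we embed $\cX$ in such a $P$, then $X^{\mathrm{an}}$ is contained in $]\cX_0[_P$, and $\spe_p$ is again restriction.

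The maps $\spe_\ell$ are functorial in $\cX$ and respect cup products. They respect the Chern classes of vector bundles on $\cX$, as one sees by mapping to Grassmannians; for rigid Chern classes, cf.~\cite{petrequin}. If $\cX$ is smooth, they are isomorphisms, compatible with the specialization of cycles of~\cite[\S 20.3]{fulton}.

\subsubsection{}\label{sss:integral}
Let $V$ be a $k$-dimensional integral closed subscheme of a projective $\F$-scheme $Y$. Choose an alteration $\tau:T\to V$ with $T$ smooth and projective~\cite{dejong:alterations}. For $b\in H^{2k}_\ell(Y)(k)$, set
\[
 \int_Vb=\frac{1}{\deg\tau}\int_T\tau^*b.
\]
This is independent of $\tau$, since any two alterations are dominated by a third. It extends linearly to $k$-cycles. It is compatible with push-forward of cycles and with capping by Chern classes, because this is so on smooth projective varieties.

\begin{lem}\label{lem:degree}
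Let $\cW$ be a model of a smooth projective variety $W$ of dimension $d$, and let $[\cW_0]$ be the fundamental cycle of its special fiber. For every $\ell$ and every $b\in H^{2d}_\ell(\cW_0)(d)$, we have $\int_W\spe_\ell(b)=\int_{[\cW_0]}b$.
\end{lem}
\begin{proof}
Write $[\cW_0]=\sum_{j=1}^nm_jV_j$, and choose alterations $\tau_j$ of the components $V_j$ as above. Choose a closed point $y_j\in V_j$, lying on no other component, at which $V_j$ is smooth and $\cW_0$ is Cohen--Macaulay, and over which $\tau_j$ is finite flat. Descend everything to some $\OO_L$.

Lift a regular system of parameters of $V_j$ at $y_j$ to the local ring of $\cW$. The lifts form a regular sequence on $\cW_0$, generating an ideal of colength $m_j$. Since $\OO_L$ is henselian, they cut out near $y_j$ a regularly immersed closed subscheme $P_j\subset\cW$, finite and flat of degree $m_j$ over $\OO_L$.

Let $b_j$ be the restriction to $\cW_0$ of $\ch_d$ of the perfect complex $\OO_{P_j}$. Then $\int_{V_i}b_j=\delta_{ij}$ and $\int_W\spe_\ell(b_j)=m_j$, so the formula holds for $b_j$. The $b_j$ are linearly independent, and $H^{2d}_\ell(\cW_0)$ has dimension $n$. Hence they form a basis.
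\end{proof}

\subsection{Weights}

\subsubsection{}\label{sss:covering}
A \textbf{smooth covering} of a projective $\F$-scheme $Y$ is a finite family of closed subschemes $Y_i$, whose union is $Y$ as a set, such that $Y_I=\bigcap_{i\in I}Y_i$ is smooth for every non-empty set of indices $I$.

\begin{lem}\label{lem:weights}
Let $\cA$ be a model of an abelian variety $A$, and let $j:\cA_0\to Y$ be a map to a scheme with a smooth covering. Suppose that $e\in H^{2m}_\ell(Y)(m)$ vanishes on every $Y_i$, and that
\[
 \spe_\ell(j^*e)=\gamma_\ell-\spe_\ell(j^*\ch_m(\xi))
\]
for some $\xi\in K_0(Y)$ and some Hodge class $\gamma$ of codimension $m$, possibly zero. Then both sides vanish.
\end{lem}
\begin{proof}
Descend the data to $\OO_L$, for $L$ large, and let $\Phi$ be the geometric Frobenius of its residue field. Let $E$ be the kernel of
\[
 H^{2m}_\ell(Y)(m)\to\bigoplus_iH^{2m}_\ell(Y_i)(m).
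\]
By the Mayer--Vietoris spectral sequence, $E$ is a successive extension of subquotients of the spaces $H^n_\ell(Y_I)(m)$ with $n<2m$. By the Weil conjectures, and~\cite{katz_messing} when $\ell=p$, the operator $\Phi$ does not have the eigenvalue $1$ on $E$. On the other hand, it fixes $\ch_m(\xi)$.

By~\cite[2.9, 2.11]{deligne}, we may assume that the \'etale realizations of $\gamma$ are invariant under $\operatorname{Gal}(\Qp/L)$. Suppose that $\ell\neq p$, and lift $\Phi$ to this Galois group. Then $\spe_\ell\circ j^*$ is $\Phi$-equivariant. The displayed class is fixed by $\Phi$ and lies in the image of $E$, so it is zero.

Suppose that $\ell=p$. After enlarging $L$, there is an alteration $\cW\to\cA$ with $\cW$ projective and strictly semi-stable over $\OO_L$~\cite[6.5]{dejong:alterations}. Pull-back to its generic fiber $W$ is injective on de Rham cohomology. The Hyodo--Kato isomorphism equips $H^{2m}_{\dR}(W)(m)$ with a linear action of $\Phi$, for which the map $\spe_p$ of $\cW$ is equivariant; cf.~\cite{chiarellotto,ertl_yamada}.

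By the theorem of Blasius and Wintenberger, the $p$-adic comparison isomorphism carries the de Rham realization of $\gamma$ to its $p$-adic \'etale realization; cf.~\cite{blasius} and~\cite[3.1.4]{mp}. The latter is Galois invariant. The semi-stable comparison theorem~\cite{tsuji} therefore shows that the pull-back of $\gamma_p$ to $W$ is fixed by $\Phi$. We conclude as before.
\end{proof}

\subsection{Good reduction}

We will use the following two results.

\begin{thm}[OpenAI~\cite{openai:rationality}]\label{thm:good}
Let $B$ be an abelian variety over $\Qb$ with good reduction $B_0$, and let $\beta$ be a Hodge class of codimension $r$ on $B$. There exists $z\in\CH^r(B_0)$ with $\spe_\ell(\cl(z))=\beta_\ell$ for all $\ell$, including $\ell=p$.
\end{thm}

\begin{thm}[OpenAI, Milne, Kahn]\label{thm:kahn}
Let $B_0$ be an abelian variety over $\F$. Rational and numerical equivalence agree on $B_0$, and $K_n(B_0)=0$ for $n>0$.
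\end{thm}

Indeed, the Hodge conjecture for CM abelian varieties~\cite{openai:cm} implies the full Tate conjecture for abelian varieties over finite fields; cf.~\cite{milne:lefschetz} and~\cite[3.1]{milne:report}. For such a variety, the full Tate conjecture implies both assertions, by~\cite[1.10, 2.2]{kahn}. They pass to the limit over finite fields.

\subsubsection{}
We will say that a smooth projective $\Zp$-scheme $\cD$ is \textbf{of abelian type} if the Chow motive of its generic fiber $D$ is a finite direct sum of Tate twists of motives $h(B)$, where each $B$ is an abelian variety defined over $\Qb$.

\begin{prp}\label{prp:abeliantype}
Suppose that $\cD$ is of abelian type.
\begin{enumerate}
\item\label{ab:special} For every Hodge class $\beta$ on $D$, there is a cycle $z$ on $\cD_0$ with $\spe_\ell(\cl(z))=\beta_\ell$ for all $\ell$.
\item\label{ab:inject} For $\ell\neq p$, the $\ell$-adic cycle class map is injective on $\CH^*(\cD_0)$.
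\item\label{ab:parshin} $K_n(\cD_0)=0$ for $n\neq 0$.
\end{enumerate}
\end{prp}
\begin{proof}
Write $h(D)\simeq\bigoplus_jh(B_j)(-n_j)$. The isomorphism is defined over some $L$. Up to a twist, the $\ell$-adic cohomology of $B_j$ is then a summand of that of $D$, and so is unramified for $\ell\neq p$. By the N\'eron--Ogg--Shafarevich criterion, $B_j$ has good reduction $B_{j,0}$.

Specialization of cycles respects the composition of correspondences. We thus obtain an isomorphism $h(\cD_0)\simeq\bigoplus_jh(B_{j,0})(-n_j)$, compatible with the original one under all the maps $\spe_\ell$. Assertion~\eqref{ab:special} now follows from~\eqref{thm:good}, applied to the components of $\beta$. The other assertions follow from~\eqref{thm:kahn}: Chow correspondences act on Chow groups and on rational $K$-groups, and negative $K$-groups of a regular scheme vanish.
\end{proof}

\section{The degenerating family}\label{sec:family}

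\subsection{Compactifications}

\subsubsection{}
Fix a symplectic space $H$ over $\Q$ with a self-dual lattice. Let $K'=K'_pK'^p$ be a neat compact open subgroup of $\operatorname{GSp}(H)(\mathbb{A}_f)$ preserving the lattice, where $K'_p$ is its full stabilizer at $p$. Let $\cM$ be the associated Siegel moduli scheme over $\Z_{(p)}$.

By a \textbf{cone decomposition} we will mean an admissible one that is complete, smooth, projective and without self-intersections. Such a $\Sigma$ gives a smooth projective compactification $\cM^\Sigma$, whose boundary is a relative divisor with simple normal crossings. The universal abelian scheme extends to a semi-abelian scheme $\cG$ over $\cM^\Sigma$, of constant toric rank along each stratum; cf.~\cite[Ch.~IV, V]{faltings_chai}.

We also need a \emph{proper} extension of the universal family. It is provided by~\cite[VI.1.1]{faltings_chai} and~\cite[Theorem~2.15]{lan}:

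\begin{thm}[Faltings--Chai, Lan]\label{thm:kuga}
There are a smooth projective $\Z_{(p)}$-scheme $\cY$ and a map $f:\cY\to\cM^\Sigma$ with the following properties:
\begin{enumerate}
\item Over $\cM$, it is an abelian scheme isogenous to the universal one.
\item The complement of $f^{-1}(\cM)$ is a relative divisor $\bigcup_iD_i$ with simple normal crossings, and $f$ is log smooth for the log structures given by the boundaries.
\item\label{kuga:forms} $\Omega^1_{\cY/\cM^\Sigma}(\log)$ is the pull-back of a vector bundle on $\cM^\Sigma$.
\item The sheaves $R^nf_*\Omega^\bullet_{\cY/\cM^\Sigma}(\log)$ are locally free. With their Gauss--Manin connections, they are the canonical extensions of relative de Rham cohomology.
\end{enumerate}
\end{thm}

\subsubsection{}
Let $(G,X_G)$ be a Shimura datum embedded in the Siegel datum of $H$, and let $K=K_pK^p\subset K'$ be a compact open subgroup of $G(\mathbb{A}_f)$. Let $E$ be the reflex field, and let $v\mid p$ be the place given by $E\subset\C=\Qp$. Write $\cS^\Sigma_K$ for the normalization of $\cM^\Sigma\otimes\OO_{E,(v)}$ in the Shimura variety $\Sh_K=\Sh_K(G,X_G)$. Its \textbf{boundary} is the pre-image of that of $\cM^\Sigma$. The following is part of~\cite[Theorems~1 and~4.1.5]{mp}.

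\begin{thm}[Madapusi Pera]\label{thm:flat}
No irreducible component of the special fiber of $\cS_K^\Sigma$ is contained in the boundary.
\end{thm}

\subsection{The fibers over a boundary divisor}

\subsubsection{}
Let $\partial\subset\cM^\Sigma$ be the union of the strata of codimension one. It is a smooth divisor in the open subscheme $\cM^1=\cM\cup\partial$. From now on we restrict $\cY$ and the $D_i$ over $\cM^1$. For $I\neq\emptyset$, set $D_I=\bigcap_{i\in I}D_i$.

\begin{lem}\label{lem:smooth}
The map $D_I\to\partial$ is smooth and projective.
\end{lem}
\begin{proof}
Choose local coordinates $q,s_1,\ldots,s_m$ on $\cM^1$ over $\Z_{(p)}$, with $\partial=\{q=0\}$. By log smoothness, the forms $f^*ds_j$ are linearly independent in every fiber of $\Omega^1_{\cY}(\log)$. The map $\Omega^1_{\cY}|_{D_I}\to\Omega^1_{\cY}(\log)|_{D_I}$ factors through $\Omega^1_{D_I}$. So they are independent in every fiber of $\Omega^1_{D_I}$ as well. As $D_I$ is smooth over $\Z_{(p)}$, this proves smoothness. Projectivity is inherited from $f$.
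\end{proof}

\begin{lem}\label{lem:motive}
Suppose that the generic point of $t\in\partial(\Zp)$ is defined over $\Qb$. Then $D_I\times_{\partial,t}\Spec\Zp$ is of abelian type.
\end{lem}
\begin{proof}
Let $D$ be a connected component of the generic fiber, viewed over $\Qb$. By~\eqref{lem:smooth}, the $D_j$ with $j\notin I$ cut out a simple normal crossings divisor on it. Let $m_i>0$ be the multiplicity of $f^*q$ along $D_i$. Taking residues along the $D_i$ with $i\in I$ gives an exact sequence
\[
 0\to\Omega^1_D(\log)\to\Omega^1_{\cY/\cM^\Sigma}(\log)|_D\to\OO_D^I/\OO_D\cdot(m_i)_{i\in I}\to 0.
\]
The middle term is a trivial bundle by~\eqref{thm:kuga}\eqref{kuga:forms}, and the last term is trivial since we are in characteristic $0$. As $D$ is connected and projective, $\Omega^1_D(\log)$ is trivial too.

By a theorem of Winkelmann~\cite{winkelmann}, in the algebraic form of~\cite[\S 2.5]{brion}, a smooth projective variety with trivial logarithmic cotangent bundle has the shape $J\times^TF$. Here $J$ is an extension of an abelian variety $B$ by a torus $T$, and $F$ is a smooth complete toric variety for $T$.

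The fixed locus of a general cocharacter of $T$ on $D$ is therefore $B\times F^T$, a finite disjoint union of copies of $B$. For a $\mathbb{G}_m$-action on a smooth projective variety, the Chow motive is a direct sum of Tate twists of the motives of the fixed components; cf.~\cite[\S 3]{brosnan}. The lemma follows.
\end{proof}

\section{Transport within a residue disc}\label{sec:transport}

We fix an abelian variety $A$ over $\Qp$ and a Hodge class $\gamma$ of codimension $r$ on it. The aim of this section is to prove~\eqref{thm:transport}.

\subsection{The statement}

\subsubsection{}\label{sss:setup}
Theorem~\ref{main} is insensitive to isogenies. Indeed, given a map $A\to A'$ and a model $\cA'$ of $A'$, the closure of the graph in the product of any model of $A$ with $\cA'$ is a model of $A$ mapping to $\cA'$.

So we may assume that $A$ is principally polarized. Let $H=H_1(A(\C),\Q)$, let $G$ be the Mumford--Tate group of $A$, and let $X_G$ be the conjugacy class of its Hodge structure. For sufficiently small $K'^p$ and suitable $K\subset K'$, we are in the situation of \S\ref{sec:family}, and $A$ defines a point $x\in\Sh_K(\Qp)$. Choose $L\supset E$ over which $x$ is rational.

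\begin{lem}\label{lem:ray}
We can choose $\Sigma$ so that the image of $x$ in $\cM^\Sigma(\OO_L)$ factors through $\cM^1$.
\end{lem}
\begin{proof}
Start with any $\Sigma$. Consider the closures of the codimension one strata that contain the reduction of $x$, and let $a_1,\ldots,a_n>0$ be their intersection numbers with $x$. If $n\geq 2$, blow up the intersection of the first two. This amounts to a star subdivision of $\Sigma$, which is again a cone decomposition in our sense. It replaces $(a_1,a_2)$ by $(\min(a_1,a_2),|a_1-a_2|)$, and so lowers $\sum_ia_i$. After finitely many steps we have $n\leq 1$.
\end{proof}

\subsubsection{}\label{sss:local}
Fix such a $\Sigma$. Let $\cS$ be the normalization of $\cS^\Sigma_K\otimes\OO_L$. Then $x$ extends to a point of $\cS(\OO_L)$; let $x_0$ be its reduction. Let $q$ be the pull-back of a local equation for $\partial$ near $x_0$, with $q=1$ if $A$ has good reduction.

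We will need two forms of the residue disc at $x_0$.
\begin{itemize}
\item Let $R$ be the strict henselization of $\cS$ at $x_0$. It is a normal domain, and $x$ gives a point of $\Spec R[p^{-1}]$ over the maximal unramified extension $L^{\mathrm{ur}}$. A connected scheme with a rational point is geometrically connected. Hence $R[p^{-1}]\otimes_{L^{\mathrm{ur}}}\Qp$ is a normal domain. We write $U$ for the locus $q\neq 0$ in its spectrum. It is connected.
\item Let $\mathfrak{T}$ be the tube of $x_0$ in the rigid generic fiber of $\cS$. It is normal, and it is connected by~\cite[7.3.5]{dejong:formal}. Since it contains the $L$-point $x$, it remains connected over all finite extensions of $L$.
\end{itemize}

Let $\overline{S}$ be the connected component of $\cS\otimes\Qp$ containing $x$, and let $S\subset\overline{S}$ be the complement of the boundary. Both residue discs map to $\overline{S}$. Since $G$ fixes $\gamma$, there is a section $\Gamma$ of $R^{2r}f_*\Q(r)$ over $S(\C)$ that is everywhere a Hodge class and has the value $\gamma$ at $x$. Here, and below, we replace $A$ by the isogenous fiber of $\cY$ at $x$.

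\begin{lem}\label{lem:lift}
There is a point $t\in\cS(\Zp)$ reducing to $x_0$, whose generic point is defined over $\Qb$, and which lies over $\partial$ if $A$ has bad reduction.
\end{lem}
\begin{proof}
For a variety over $\Qb$, the $\Qb$-points are $p$-adically dense among the $\Qp$-points. Moreover, reducing to $x_0$ is a $p$-adically open condition. In the case of good reduction, we can thus take for $t$ an approximation to $x$.

Suppose that $A$ has bad reduction. The generic points of the special fiber of $\cS$ map to generic points of the special fiber of $\cS_K^\Sigma$. So, by~\eqref{thm:flat}, no component of the divisor $\{q=0\}$ lies in the special fiber. A component through $x_0$ is therefore flat over $\OO_L$, and has a $\Zp$-point reducing to $x_0$. The boundary of $\cS\otimes\Qp$ is defined over $\Qb$, so we can approximate this point within the boundary.
\end{proof}

\subsubsection{}\label{sss:fibers}
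Fix such a $t$. Let $Y$ be the fiber of $f$ at the $\F$-point $x_0$, and let $Z$ be its fiber at the generic point of $t$. In the case of bad reduction, set $\cD_I=D_I\times_{\partial,t}\Spec\Zp$. In the case of good reduction, take a single index, and let $\cD_1$ be the abelian scheme obtained by pulling $\cY$ back along $t$.

In either case, each $\cD_I$ is smooth, projective and of abelian type, by~\eqref{lem:smooth} and~\eqref{lem:motive}. Write $Z_I$ and $Y_I$ for its generic and special fibers. The $Z_i$ cover $Z$, and the $Y_i$ form a smooth covering of $Y$.

Finally, let $\cA$ be the closure of $A$ in the pull-back of $\cY$ along $x:\Spec\Zp\to\cM^1$. It is a model of $A$, and comes with a closed immersion $j:\cA_0\to Y$.

\begin{thm}\label{thm:transport}
There exist cycles $z_i\in\CH^r(Y_i)$ and, for every prime $\ell$, a class $b_\ell\in H^{2r}_\ell(Y)(r)$ such that:
\begin{enumerate}
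\item\label{transport:components} $b_\ell|_{Y_i}=\cl(z_i)$ for all $i$;
\item\label{transport:generic} $\spe_\ell(j^*b_\ell)=\gamma_\ell$.
\end{enumerate}
\end{thm}

The classes $b_\ell$ will be the realizations of a single Betti class on $Z$. The proof is completed in~\eqref{sss:end}.

\subsection{The Betti class}

\subsubsection{}
By proper base change, a class in $H^{2r}(Z(\C),\Q(r))$ is the same as a germ, at the complex point $t\in\overline{S}(\C)$, of a section of the pull-back of $R^{2r}f_*\Q(r)$.

\begin{lem}\label{lem:betti}
There is a class $a\in H^{2r}(Z(\C),\Q(r))$ whose restriction to each $Z_i$ is a Hodge class, and whose germ agrees with $\Gamma$ away from the boundary.
\end{lem}
\begin{proof}
In the case of good reduction, take $a=\Gamma_t$. Otherwise, let $t'\in\partial(\C)$ be the image of $t$. Choose algebraic local coordinates $q,s_1,\ldots,s_m$ at $t'$, and a small polydisc $\Delta\times\Delta^m$ in these coordinates. Over $\Delta^*\times\Delta^m$, the sheaf $R^{2r}f_*\Q(r)$ is a local system. Its monodromy $T=\exp(N)$ is unipotent, since the universal abelian scheme has a semi-abelian extension.

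Since $\overline{S}$ is normal, $t$ has arbitrarily small neighborhoods $\Omega$ such that $\Omega^*=\Omega\cap S(\C)$ is connected. Take a holomorphic disc in $\Omega$ meeting the boundary only at $t$. The function $q$ vanishes on it to some order $e\geq 1$, so the value of $\Gamma$ at a point of the punctured disc is fixed by $T^e$. By unipotence it is fixed by $T$. Hence $\Gamma|_{\Omega^*}$ is the pull-back of a section $\gamma'$ of the local system over $\Delta^*\times\Delta^m$.

Being killed by $N$, the section $\gamma'$ extends holomorphically to the canonical extension, in which $F^0$ is a sub-bundle~\cite{schmid}. Along the punctured disc it lies in $F^0$. By continuity, the same is true at $t'$.

Let $C$ be the curve $\{s_1=\cdots=s_m=0\}$, and let $H_{\lim}$ be the limit mixed Hodge structure of $R^{2r}f_*\Q(r)$ along $C$ at $t'$. We have shown that $\gamma'$ is a rational element of $F^0H_{\lim}\cap\ker N$. The scheme $f^{-1}(C)$ is smooth along $Z$, because the $f^*ds_j$ are independent. By the local invariant cycle theorem~\cite[6.2.9]{bbd}, the map
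\[
 \rho:H^{2r}(Z(\C),\Q(r))\to\ker N\subset H_{\lim}
\]
is surjective. It is a morphism of mixed Hodge structures; cf.~\cite[Ch.~11]{peters_steenbrink}.

The source of $\rho$ has weights $\leq 0$. Its quotient $\gr^W_0$ embeds in $\bigoplus_iH^{2r}(Z_i(\C),\Q(r))$, and so is polarizable. The image of $\gamma'$ in $\gr_0^W\ker N$ is a Hodge class. By semi-simplicity, it lifts to a Hodge class in $\gr^W_0$ of the source. Let $a_0$ be a rational representative of this lift. By strictness, $\gamma'-\rho(a_0)=\rho(a_1)$ for a rational class $a_1\in W_{-1}$. Since $a_1$ vanishes on every $Z_i$, the class $a=a_0+a_1$ has the required properties.
\end{proof}

\subsection{The $\ell$-adic realizations}

\subsubsection{}\label{sss:elladic}
Let $\ell\neq p$. Specialization along $t$ gives a map $H^{2r}_\ell(Y)\to H^{2r}_{\text{\'et}}(Z,\Q_\ell)$. It is an isomorphism, by the Mayer--Vietoris spectral sequence and smooth proper base change for the $\cD_I$. Let $b_\ell\in H^{2r}_\ell(Y)(r)$ be the class corresponding to $a$.

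\begin{lem}\label{lem:elladic}
We have $\spe_\ell(j^*b_\ell)=\gamma_\ell$.
\end{lem}
\begin{proof}
Since $R$ is strictly henselian, $b_\ell$ extends uniquely to a section $\tilde{b}$ of $R^{2r}f_*\Q_\ell(r)$ over $\Spec R$. The points $x$ and $t$ both lift to $\Zp$-points of $\Spec R$. The values of $\tilde{b}$ at their generic points are $\spe_\ell(j^*b_\ell)$ and $a$, respectively.

Over $U$ the sheaf is lisse, and has the two sections $\tilde{b}$ and $\Gamma_\ell$. As $U$ is connected and contains $x$, it suffices to show that they agree at one geometric point.

After scaling, we may take $a$ and $\Gamma$ to be integral and work modulo $\ell^n$. The class $a$ then defines a section on a connected \'etale neighborhood $V$ of $t$ in $\overline{S}$. By~\eqref{lem:betti}, this section agrees with $\Gamma$ at the complex points of $V$ that are near $t$ and off the boundary. Since $V$ is normal, they agree on all of $V\times_{\overline{S}}S$. Hence they agree off the boundary in the strict henselization of $\overline{S}$ at $t$. This non-empty scheme maps to $U$, and on it the section defined by $a$ is the pull-back of $\tilde{b}$.
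\end{proof}

\subsection{The rigid realization}

\subsubsection{}\label{sss:rigid}
Let $\mathfrak{D}$ be the tube of the image of $x_0$ in $\cM^\Sigma$; it is an open polydisc. The tube of $Y$ in the smooth scheme $\cY$ is $f^{-1}(\mathfrak{D})$. Therefore
\[
 H^{2r}_p(Y)=H^{2r}_{\dR}(f^{-1}(\mathfrak{D})).
\]
Here and below we pass to finite extensions of $L$ as needed, and take the limit.

Let $\widehat{Z}$ be the formal completion of $\cY\otimes\Qp$ along $Z$. By~\cite[IV.1.1]{hartshorne}, we have $H^{2r}_{\dR}(\widehat{Z})=H^{2r}(Z(\C),\C)$. By GAGA, this space can also be computed from the completion of either the rigid or the complex analytification. In particular, there is a restriction map
\begin{equation}\label{eqn:restrict}
 H^{2r}_{\dR}(f^{-1}(\mathfrak{D}))\to H^{2r}_{\dR}(\widehat{Z}).
\end{equation}

This map is an isomorphism. Indeed, it can be defined in all degrees for any union of the schemes $\cD_I$, using the tube of the special fiber and the completion along the generic fiber. For a single $\cD_I$, both sides restrict isomorphically to $H^*_{\dR}(Z_I)$. Both sides have Mayer--Vietoris sequences for closed coverings; cf.~\cite{berthelot} and~\cite[II.4.1]{hartshorne}. So the claim follows by induction on the number of terms in the union.

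Let $b_p\in H^{2r}_p(Y)(r)$ be the class corresponding to $a$ under~\eqref{eqn:restrict}.

\begin{lem}\label{lem:rigid}
We have $\spe_p(j^*b_p)=\gamma_p$.
\end{lem}
\begin{proof}
Set $\cH=R^{2r}f_*\Omega^\bullet_{\cY/\cM^\Sigma}(\log)$. Through the map $\Omega^\bullet_{\cY}\to\Omega^\bullet_{\cY/\cM^\Sigma}(\log)$, the class $b_p$ defines a rigid analytic section $\sigma$ of $\cH$ over $\mathfrak{D}$. Its value at $x$ is the restriction of $b_p$ to the fiber $A$, which is $\spe_p(j^*b_p)$.

In the same way, $a$ extends to the pre-image of a small complex polydisc around the image $t'$ of $t$, and defines a holomorphic section $\sigma'$ of $\cH$ there. By the theorem on formal functions, the completed stalk of $\cH$ at $t'$ is the relative logarithmic de Rham cohomology of $\widehat{Z}$. Hence the formal germs of $\sigma$ and $\sigma'$ at $t'$ depend only on the images of $b_p$ and $a$ in $H^{2r}_{\dR}(\widehat{Z})$. These images are equal, so the formal germs are equal.

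Let $\Gamma_{\dR}$ be the de Rham realization of $\Gamma$. It is an algebraic section of $\cH$ over $S$, since the Gauss--Manin connection is regular. By~\eqref{lem:betti}, it agrees near $t$ with the pull-back of $\sigma'$. For $n$ large,
\[
 q^n(\sigma-\Gamma_{\dR})
\]
is therefore a section of the vector bundle $\cH$ over $\mathfrak{T}$ with vanishing formal germ at $t$. As $\mathfrak{T}$ is normal and connected, this section is zero. Since $q(x)\neq 0$, we obtain $\sigma(x)=\Gamma_{\dR}(x)=\gamma_p$.
\end{proof}

\subsubsection{}\label{sss:end}
We can now put the realizations together.

\begin{proof}[Proof of~\eqref{thm:transport}]
Assertion~\eqref{transport:generic} is~\eqref{lem:elladic} and~\eqref{lem:rigid}. By construction, for every $\ell$, the specialization isomorphism of the smooth scheme $\cD_i$ carries $b_\ell|_{Y_i}$ to the $\ell$-component of $a|_{Z_i}$. The latter is a Hodge class by~\eqref{lem:betti}. So~\eqref{prp:abeliantype}\eqref{ab:special} gives a cycle $z_i$ that satisfies~\eqref{transport:components} for all $\ell$ at once.
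\end{proof}

\section{Vector bundles and cycles on the special fiber}\label{sec:proofs}

\subsection{Gluing}

We keep the notation of \S\ref{sec:transport}.

\begin{prp}\label{prp:gluing}
The sequence
\[
 0\to K_0(Y)\to\bigoplus_iK_0(Y_i)\to\bigoplus_{i<i'}K_0(Y_i\cap Y_{i'})
\]
is exact.
\end{prp}
\begin{proof}
On noetherian $\F_p$-schemes, $K$-theory agrees with homotopy $K$-theory after inverting $p$; cf.~\cite{weibel} and~\cite[9.6]{thomason}. Homotopy $K$-theory is invariant under nilpotent thickenings and satisfies descent for finite closed coverings; cf.~\cite{weibel,cisinski}. With our rational coefficients, there is therefore a spectral sequence
\[
 E_1^{m,n}=\bigoplus_{|I|=m+1}K_{-n}(Y_I)\Longrightarrow K_{-m-n}(Y).
\]
By~\eqref{prp:abeliantype}\eqref{ab:parshin}, it is concentrated in the row $n=0$. Hence $K_0(Y)=E_2^{0,0}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
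Let $z_i$ and $b_\ell$ be as in~\eqref{thm:transport}. The restrictions of $z_i$ and $z_{i'}$ to $Y_i\cap Y_{i'}$ have the same $\ell$-adic class, namely the restriction of $b_\ell$. By~\eqref{prp:abeliantype}\eqref{ab:inject}, they are equal in the Chow group.

For smooth varieties, the Chern character is an isomorphism $K_0\simeq\CH^*$ commuting with pull-back. Let $\xi_i\in K_0(Y_i)$ be the element with $\ch(\xi_i)=z_i$. By~\eqref{prp:gluing}, the $\xi_i$ are the restrictions of an element $\xi_Y\in K_0(Y)$. Since $Y$ is projective, this is a rational combination of vector bundles.

The class $e=b_\ell-\ch_r(\xi_Y)$ vanishes on every $Y_i$, and
\[
 \spe_\ell(j^*e)=\gamma_\ell-\spe_\ell(j^*\ch_r(\xi_Y)).
\]
By~\eqref{lem:weights}, this is zero. For $m\neq r$, the same lemma applies to $e=-\ch_m(\xi_Y)$ and the zero Hodge class, and gives $\spe_\ell(j^*\ch_m(\xi_Y))=0$. So $\xi=j^*\xi_Y$ satisfies the theorem.
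\end{proof}

\subsection{Arbitrary models}

\begin{proof}[Proof of Theorems~\ref{cycles} and~\ref{rationality}]
Let $w:W\to X$ be a surjection from a product of curves. After passing to covers, we may assume that the curves have positive genus. Then the Albanese map $u:W\to A$ induces a surjection $u^*$ on cohomology. The map $w_*$ is also surjective, being dual to the injection $w^*$. By the semi-simplicity of polarizable Hodge structures, we have $\gamma=w_*u^*\beta$ for a Hodge class $\beta$ on $A$, of codimension $r=\dim W-k$.

Apply Theorem~\ref{main} to $\beta$, obtaining a model $\cA$ and a class $\xi$. Let $\cW$ be the closure of $W$ in the product of $\cA$, $\cX$ and any model of $W$. It is a model of $W$, and we have maps $u_0:\cW_0\to\cA_0$ and $w_0:\cW_0\to\cX_0$. Set
\[
 z=w_{0*}\bigl(\ch_r(u_0^*\xi)\cap[\cW_0]\bigr)\in\CH_k(\cX_0).
\]
For $b\in H^{2k}_\ell(\cX_0)(k)$, we find, using~\eqref{lem:degree} and~\eqref{sss:integral}:
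\begin{align*}
 \int_X\gamma_\ell\cup\spe_\ell(b)
 &=\int_Wu^*\beta_\ell\cup w^*\spe_\ell(b)
 =\int_W\spe_\ell\bigl(\ch_r(u_0^*\xi)\cup w_0^*b\bigr)\\
 &=\int_{[\cW_0]}\ch_r(u_0^*\xi)\cup w_0^*b=\int_zb.
\end{align*}
This proves Theorem~\ref{cycles}. If $b$ is a monomial in Chern classes, then $\int_zb$ is the degree of the zero-cycle obtained by capping $z$ with that monomial. This is a rational number defined without reference to $\ell$, which proves Theorem~\ref{rationality}.
\end{proof}

\subsection{The graded pieces}

\begin{proof}[Proof of Theorem~\ref{graded}]
The statement is invariant under isogeny, so we can return to the notation of \S\ref{sec:transport}. Let $\cG_0$ be the fiber of $\cG$ at $x_0$, and use the principal polarization to identify $\Lambda'$ with $\Lambda$.

Since $R$ is strictly henselian, the $\ell$-power torsion points of $\cG_0$ lift uniquely to sections of $\cG$ over $R$. Thus $\Lambda^\vee\otimes\Q_\ell(1)\subset V_\ell(\cG_0)$ define constant subsheaves $W_{-2}\subset W_{-1}$ of the lisse sheaf $V_\ell(\cG)$ on $U$. They are exact annihilators of each other under the Weil pairing, since this holds at $x$. We obtain a filtration over $U$ that restricts to the weight filtration at $x$, and whose graded sheaf is constant, equal to the $\ell$-adic realization of $M$. As $U$ is connected, we may prove the assertions for $\Gamma_\ell$ near $t$, just as in~\eqref{lem:elladic}.

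The point $t$ maps $\Spec\Zp$ into a single stratum. So $t^*\cG$ is an extension, by a torus with rational character group $\Lambda$, of an abelian scheme with special fiber $B_0$. The generic fiber $B$ of this abelian scheme is defined over $\Qb$. The limit mixed Hodge structure on $H_1$ at $t$ has $W_{-1}=H_1(\cG_t(\C),\Q)$. Its weight filtration therefore induces the one just constructed, and its graded Hodge structure is
\[
 \Lambda^\vee(1)\oplus H_1(B(\C),\Q)\oplus\Lambda.
\]

By the proof of~\eqref{lem:betti}, $\Gamma$ defines a rational element of $F^0\cap W_0$ in the limit of $H^{2r}(r)$. Its image in $\gr_0^W$ is thus a Hodge class in
\[
 \bigoplus_{i+n+i'=2r,\;n+2i'=2r}
 \textstyle\bigwedge^{i}\Lambda^\vee\otimes H^n(B(\C),\Q(n/2))\otimes\bigwedge^{i'}\Lambda .
\]
Expand it in bases of the exterior powers of $\Lambda$ and $\Lambda^\vee$. The coefficients are Hodge classes on $B$. By~\eqref{thm:good}, they specialize to cycles on $B_0$ that are independent of $\ell$, and these cycles define the required class.
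\end{proof}

\end{document}
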